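\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
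\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\title{Gogolin's law and Yaglom limits for eigenfunctions of the Anderson model on the line and on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact long-distance asymptotics of averaged eigenfunction correlations in the Anderson model on $\ZZ$ and on regular trees. The results hold at any disorder strength and throughout the point spectrum, for single-site densities dominated by a Cauchy density. Three regimes occur. In particular, the density--density correlation at distance $n$ is asymptotic to $c\,n^{-3/2}\e^{-\alpha n}$, the form predicted by Gogolin on the line and by Zirnbauer, Mirlin and Fyodorov on the tree. An eigenfunction that contributes to this correlation divides its mass between the two ends according to the arcsine law, whatever the energy, the disorder and the degree. On the line, we also identify the decay rate of the mean eigenfunction correlator for bounded potentials and show that it is strictly smaller than the minimal Lyapunov exponent.
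\end{abstract}

\section{Introduction}

The Anderson model \cite{anderson} describes a quantum particle moving in a random potential. We consider it on the tree $\TT$ in which every vertex has $K+1$ neighbors. Thus $K=1$ gives the line $\ZZ$ and $K\ge2$ gives the Bethe lattice. The Hamiltonian acts in $\ell^2(\TT)$ by
\[
(H\psi)(x)=V_x\psi(x)-\sum_{y\sim x}\psi(y),
\]
where the $V_x$ are i.i.d.\ with a density $\rho$. Our standing assumption is that
\begin{equation}\label{dens}
\rho(y)\le \frac{C}{1+y^2},\qquad y\in\RR,
\end{equation}
for some $C<\infty$. It covers the uniform, Gaussian and Cauchy laws of any width.

The eigenvalues $E_j$ of $H$ are almost surely simple \cite{jl}. Let $\psi_j$ be the normalized eigenfunctions, and fix a ray $x_0,x_1,\dots$ in $\TT$. For $a,b>0$, the correlation function $\cC_{a,b}(n,E)$ is the density defined by
\begin{equation}\label{corr}
\EE\sum_{j:\,E_j\in I}|\psi_j(x_0)|^a|\psi_j(x_n)|^b=\int_I\cC_{a,b}(n,E)\,\d E,\qquad I\subset\RR\text{ Borel}.
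\end{equation}
Two cases are of special interest. For $a=b=2$ and $I=\RR$, the left side is the long-time average of the probability that a particle started at $x_0$ is found at $x_n$. For $a=b=1$, it is the mean eigenfunction correlator, through which dynamical localization is usually expressed.

The physics literature makes a precise prediction about $\cC_{2,2}$. For a one-dimensional system in the limit of weak disorder, Gogolin, Mel'nikov and Rashba \cite{gmr} and Gogolin \cite{gogolin} found by diagram summation that
\begin{equation}\label{gog}
\cC_{2,2}(n,E)\sim c\,n^{-3/2}\e^{-\alpha n}.
\end{equation}
In that limit $\alpha$ is only a quarter of the rate at which a typical $\psi_j^2$ decays. Kolokolov \cite{kolokolov} gave a derivation by functional integration. Supersymmetric calculations lead to the same form \eqref{gog} in the localized phase on the Bethe lattice; see Zirnbauer \cite{zirnbauer}, Mirlin and Fyodorov \cite{mf}, and Tikhonov and Mirlin \cite{tm}.

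The rigorous results that we know of concern the exponential scale. Exponential upper bounds were proved by Kunz and Souillard \cite{ks} and Ge and Zhao \cite{gz} on the line, and by Aizenman and Molchanov \cite{am} and Aizenman \cite{aizenman} on graphs that include trees. Jitomirskaya, Kr\"uger and Liu \cite{jkl} proved that the mean eigenfunction correlator of the supercritical almost Mathieu operator decays exactly at the Lyapunov rate, and asked whether this is also true for the Anderson model on $\ZZ$. Macera \cite{macera} showed that it fails at large disorder. We are not aware of a proof of \eqref{gog} for the Anderson model at a fixed disorder strength, on the line or on a tree. This paper gives one.

Our starting point is the work of Li, Zheng and Zhou \cite{lzz} on branching processes in a Brownian environment. They express the Laplace transform of the process through an exponential functional. In the weakly subcritical regime, where a factor $t^{-3/2}$ appears, they compute the Mellin transform of the limit and find a product of two factors divided by a Gamma function \cite[Lemma 2.3]{lzz}. Uniqueness for moment generating functions then shows that the Yaglom limit forgets the initial state. We carry this scheme over to eigenfunctions. The squared norm of a solution of $H\psi=E\psi$ is an exponential functional of its logarithmic amplitude, and survival corresponds to being large at both $x_0$ and $x_n$. The explicit Brownian densities used in \cite{lzz} have no counterpart here, so the factorization has to be proved in another way.

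To state the results, we fix a version of the density in \eqref{corr}. A \emph{branch} is a connected component of $\TT$ with one vertex removed. It is a rooted tree in which each vertex has $K$ children. Let $H^+$ be the restriction of $H$ to a branch, let $\nu$ be its spectral measure at the root, and put $N=\int(t-E)^{-2}\nu(\d t)$. When $N<\infty$, put
\[
\phi=(H^+-E)^{-1}\one_{\rm root},\qquad m=\phi({\rm root}),
\]
so that $\|\phi\|^2=N$. If $N<\infty$ almost surely, let $u$ equal $1$ at $x_0$ and equal the corresponding $\phi$ on each of the $K+1$ branches attached to $x_0$. Set $\psi=u/\|u\|$ and $\Sigma=\sum_{x\sim x_0}u(x)$. Then $H\psi=E\psi$ precisely when $V_{x_0}=E+\Sigma$. Define
\[
\cE=\{E\in\RR:\ \PP(N<\infty)=1\text{ and }\EE\rho(E+\Sigma)>0\}.
\]
By Lemma \ref{branch} below, almost surely all eigenvalues of $H$ lie in $\cE$, and \eqref{corr} holds with
\begin{equation}\label{version}
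\cC_{a,b}(n,E)=\EE\big[\rho(E+\Sigma)\,|\psi(x_0)|^{a-2}|\psi(x_n)|^b\big],\qquad E\in\cE,
\end{equation}
and $\cC_{a,b}=0$ off $\cE$. On the line, $\cE=\supp\rho+(-2,2)$.

For $E\in\cE$, take independent copies $V$ of $V_{x_0}$ and $m_1,m_2,\dots$ of $m$. Put
\begin{equation}\label{defA}
v=V-E-\sum_{i=1}^{K-1}m_i,\qquad A=\begin{pmatrix}v&-1\\1&0\end{pmatrix},
\end{equation}
and let $M_n$ be a product of $n$ independent copies of $A$. For $K=1$ this is the usual transfer matrix. The relevant decay rates are
\[
\alpha_b=\alpha_b(E)=-\lim_{n\to\infty}\frac1n\log\EE\|M_n\|^{-b}\quad(0<b\le1),\qquad \alpha=\alpha_1 .
\]

The first theorem contains \eqref{gog}. Its first three cases correspond to the weakly, intermediately and strongly subcritical regimes of a branching process in a random environment.

\begin{theorem}\label{main}
Let $K\ge1$, assume \eqref{dens}, and let $E\in\cE$. Then $0<\alpha_b<\alpha$ for $0<b<1$, and the following hold as $n\to\infty$.
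\begin{itemize}
\item[(i)] There is a function $\cM:(1,\infty)\to(0,\infty)$, given by \eqref{defM}, such that for all $a,b>1$,
\[
\cC_{a,b}(n,E)=\frac{\cM(a)\cM(b)}{\Gamma\big(\frac{a+b}2-1\big)}\;n^{-3/2}\e^{-\alpha n}\big(1+O(n^{-1})\big).
\]
\item[(ii)] If $a>1$, then $n^{1/2}\e^{\alpha n}\cC_{a,1}(n,E)$ has a limit in $(0,\infty)$.
\item[(iii)] If $0<b<1$ and $a+b>2$, then $\e^{\alpha_bn}\cC_{a,b}(n,E)$ has a limit in $(0,\infty)$.
\item[(iv)] The sequence $\e^{\alpha n}\cC_{1,1}(n,E)$ has a limit in $(0,\infty)$.
\end{itemize}
\end{theorem}

The second theorem describes the eigenfunctions responsible for (i). Let $\QQ_n$ be the probability measure whose density with respect to $\PP$ is proportional to the integrand in \eqref{version}. Under $\QQ_n$, the vector $\psi$ is distributed as an eigenfunction of energy $E$ sampled with weight $|\psi(x_0)|^a|\psi(x_n)|^b$. For $0\le j\le n$, let $\mu_j$ be the sum of $\psi(x)^2$ over the vertices $x$ whose nearest point in $\{x_0,\dots,x_n\}$ is $x_j$.

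\begin{theorem}\label{yaglom}
Under the assumptions of Theorem \ref{main}, let $a,b>1$.
\begin{itemize}
\item[(i)] For each $k$, the law of $(\psi(x_j)/\psi(x_0))_{1\le j\le k}$ under $\QQ_n$ converges to a probability measure that does not depend on $b$.
\item[(ii)] If $j_n\to\infty$ and $n-j_n\to\infty$, then the law of $\mu_0+\dots+\mu_{j_n}$ under $\QQ_n$ converges to the Beta distribution with parameters $\frac{a-1}2$ and $\frac{b-1}2$. For $a=b=2$ this is the arcsine law.
\end{itemize}
\end{theorem}

\begin{corollary}\label{line}
Let $K=1$, let $\rho$ be bounded with compact support, and let $\gamma(E)$ be the Lyapunov exponent. Write $\mathcal S=\supp\rho+[-2,2]$ for the almost sure spectrum.
\begin{itemize}
\item[(i)] For every $a\ge1$,
\[
-\lim_{n\to\infty}\frac1n\log\EE\sum_j|\psi_j(0)\psi_j(n)|^a=\inf_{E\in\cE}\alpha(E)<\min_{E\in\mathcal S}\gamma(E).
\]
\item[(ii)] Let $V=\lambda W$, where $W$ has a fixed law with mean $0$ and variance $1$. For $0<|E|<2$,
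\[
\alpha(E)=\frac{\lambda^2}{4(4-E^2)}+O(\lambda^3),\qquad\lambda\downarrow0 .
\]
\end{itemize}
\end{corollary}

\begin{remark}
Corollary \ref{line}(i) with $a=1$ answers the question of \cite{jkl} in the negative at every disorder strength, for these densities, and supplies the true rate. In the setting of (ii), one has $\gamma(E)=\lambda^2/(2(4-E^2))+O(\lambda^3)$; see \cite{pf}. Hence $\alpha/(2\gamma)\to1/4$, which is Gogolin's ratio.
\end{remark}

\begin{remark}
Summing \eqref{version} with $a=b=2$ over all vertices and using Theorem \ref{main}(i) gives $K\e^{-\alpha(E)}\le1$ on $\cE$. This is the localization criterion of Abou-Chacra, Anderson and Thouless \cite{aat}, rigorous forms of which appear in \cite{aw,al}. Our theorems do not require the inequality to be strict, and they assume no fractional moment bound.
\end{remark}

\begin{remark}
The proofs use both the density of the potential and the absence of cycles. They do not cover Bernoulli potentials, strips, or $\ZZ^d$ with $d\ge2$. The asymptotics in Theorem \ref{main} are for fixed $E$. After integration over $E$ we determine only the exponential rate.
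\end{remark}

\section{Proofs}

Positive constants $c,C$ may change from line to line and may depend on $\rho$, $K$, $E$ and the exponents involved. Relations between functions on the line, the circle or the plane are understood almost everywhere. We begin with consequences of the rank-one theory of Simon and Wolff \cite{sw}.

\begin{lemma}\label{branch}
For each $E$ we have $\PP(N<\infty)\in\{0,1\}$, and the value is $1$ if $K=1$. Suppose that it is $1$. Let $V$ be the potential at the root of a branch, and let $\phi_i,m_i,N_i$ refer to the branches rooted at its $K$ children. Then almost surely $\phi=m\phi_i$ on the $i$th of these, and
\begin{equation}\label{rec}
\frac1m=V-E-\sum_{i=1}^Km_i .
\end{equation}
Moreover, \eqref{version} satisfies \eqref{corr}, and almost surely every eigenvalue of $H$ lies in $\cE$.
\end{lemma}

\begin{proof}
Let $\nu_x^t$ be the spectral measure at $x$ when $V_x=t$ and the other potentials are fixed. The spectral averaging formula states that $\int\nu_x^t\,\d t$ is Lebesgue measure. It applies to $H$ and to $H^+$. Hence a fixed $E$ is almost surely not an eigenvalue of any branch. On this event, $N<\infty$ if and only if $(H^+-E)\phi=\one_{\rm root}$ has a solution in $\ell^2$, and the solution is unique.

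The restriction of such a solution to the $i$th subbranch solves the same equation there, with the right side multiplied by $m$. If $m=0$, all these restrictions vanish, which is impossible. Hence every $N_i$ is finite, the restrictions are $m\phi_i$, and the equation at the root is \eqref{rec}. In particular $\PP(N<\infty)\le\PP(N<\infty)^K$, which is the zero-one law for $K\ge2$. For $K=1$, the theorems of Furstenberg and Oseledets \cite{bl} almost surely give a nonzero, exponentially decaying solution of the eigenvalue equation on a half-line. It does not vanish at the site preceding the root, since $E$ is not an eigenvalue. A multiple of it is $\phi$.

Now fix the potential off $x_0$, and let $F$ be the set of $E$ for which $N<\infty$ on all branches attached to $x_0$. By the Aronszajn--Donoghue theorem \cite{sw}, the atomic part of $\nu_{x_0}^t$ is its restriction to $F$, and each atom satisfies $t=E+\Sigma$. The corresponding eigenfunction is $\psi$. Thus, for Borel $f\ge0$,
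\[
\int\rho(t)\int_Ff(E)\,\nu_{x_0}^t(\d E)\,\d t=\int_F\rho(E+\Sigma)f(E)\,\d E .
\]
Take $f=\one_I|\psi(x_0)|^{a-2}|\psi(x_n)|^b$ and average to obtain \eqref{corr}. Take $f=\one_{\RR\setminus\cE}$ and let $x_0$ vary to obtain the last assertion.
\end{proof}

From now on $E\in\cE$ is fixed. With $V$ and independent copies $(m_i,N_i)$ of $(m,N)$, define $v$ and $A$ by \eqref{defA}, and put
\[
w=1+\sum_{i=1}^{K-1}N_i,\qquad S=\sum_{i=1}^Km_i,\qquad \eta=1+\sum_{i=1}^KN_i,\qquad \xi=V-E-S .
\]
The variable $\xi$ has density $\rho_\xi(y)=\EE\rho(E+S+y)$. The density $\rho_v$ of $v$ is defined in the same way.

All functions of $Y=(y_1,y_2)\in\RR^2$ below are even. Put $JY=(y_2,y_1)$, and for $z>0$ define
\begin{gather*}
Pf(Y)=\EE f(AY),\qquad T_zf(Y)=\EE\big[\e^{-zwy_1^2}f(AY)\big],\qquad [f,g]=\int_{\RR^2}f(JY)g(Y)\,\d Y,\\
g_{a,z}(Y)=|y_1|^{a-2}\,\EE\big[\rho(E+S+y_2/y_1)\,\e^{-z\eta y_1^2}\big].
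\end{gather*}
We write $T=T_1$ and $g_a=g_{a,1}$. Since $\det A=1$ and $A^{-1}=JAJ$, a change of variables gives
\begin{equation}\label{sym}
[f,g]=[g,f],\qquad [Pf,g]=[f,Pg],\qquad [T_zf,g]=[f,T_zg].
\end{equation}
The next identity plays the role of the duality in \cite[Theorem 2.1]{lzz}. It replaces the normalization of an eigenfunction by the killing of a random walk in the plane.

\begin{theorem}\label{dual}
Let $a,b>0$ and $p=\frac{a+b}2-1>0$. For $n\ge1$ and $z_0,\dots,z_n>0$,
\begin{equation}\label{dualz}
\Gamma(p)\,\EE\Big[\rho(E+\Sigma)|\psi(x_0)|^{a-2}|\psi(x_n)|^b\Big(\sum_{j=0}^nz_j\mu_j\Big)^{-p}\Big]=[g_{b,z_n},T_{z_{n-1}}\cdots T_{z_1}g_{a,z_0}].
\end{equation}
In particular,
\begin{equation}\label{dual1}
\Gamma(p)\,\cC_{a,b}(n,E)=[g_b,T^{n-1}g_a].
\end{equation}
\end{theorem}

\begin{proof}
Removing the edges of the path $x_0,\dots,x_n$ splits $\TT$ into $n+1$ pieces with independent potentials. For $0<j<n$, the piece containing $x_j$ yields a copy $(v_j,w_j)$ of $(v,w)$ and a matrix $A_j$. The end pieces yield copies $(S_0,w_0)$ and $(S_n,w_n)$ of $(S,\eta)$. Write $u_j=u(x_j)$, which is nonzero. By Lemma \ref{branch},
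\begin{equation}\label{path}
(u_{j-1},u_j)=A_j(u_j,u_{j+1})\quad(0<j<n),\qquad \frac{u_{n-1}}{u_n}=V_{x_n}-E-S_n,\qquad \mu_j=\frac{w_ju_j^2}{\|u\|^2}.
\end{equation}
The expectation in \eqref{dualz} therefore equals
\[
\EE\Big[\rho(E+S_0+u_1/u_0)\,|u_0|^{a-2}|u_n|^b\Big(\sum_jz_jw_ju_j^2\Big)^{-p}\Big].
\]
The integrand is unchanged when $u$ is rescaled, so we may take $u_n=1$. Insert $\Gamma(p)X^{-p}=\int_\RR|t|^{2p-1}\e^{-t^2X}\d t$ and put $\Psi_j=tu_j$. Given all potentials except $V_{x_n}$, the variable $u_{n-1}$ has density $\rho(E+S_n+\cdot)$. Also $\d u_{n-1}\,\d t=|\Psi_n|^{-1}\d\Psi_{n-1}\,\d\Psi_n$. The left side of \eqref{dualz} becomes
\[
\int_{\RR^2}\EE\Big[|\Psi_n|^{b-2}\rho\Big(E+S_n+\frac{\Psi_{n-1}}{\Psi_n}\Big)\,\e^{-\sum_jz_jw_j\Psi_j^2}\,|\Psi_0|^{a-2}\rho\Big(E+S_0+\frac{\Psi_1}{\Psi_0}\Big)\Big]\d\Psi_{n-1}\,\d\Psi_n,
\]
where $(\Psi_{j-1},\Psi_j)=A_j(\Psi_j,\Psi_{j+1})$. Averaging over the pieces one at a time gives the right side.
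\end{proof}

The rest of the argument concerns the powers of $T$. The operator $P$ commutes with dilations, so the Mellin transform reduces it to a family of operators on the circle. Their leading eigenvalue is an even function of the Mellin variable. Since $T$ is close to $P$ near $Y=0$, this produces a square-root singularity in the resolvent of $T$. For $b>1$ the singularity gives the factor $n^{-3/2}$, and its coefficient has rank one. For $b=1$, the function $g_b$ is too large at the origin and contributes an extra pole. For $b<1$, the killing is a summable perturbation. Expanding a resolvent at a threshold is a classical device in scattering theory \cite{jk}. Without killing, the Mellin decomposition is the one behind Bougerol's local limit theorem \cite{bougerol}.

\subsection{The operators without killing}

Let $\Sc$ be the unit circle, and let $L^2(\Sc)$ denote the even square-integrable functions on it. Write $A\cdot\theta=A\theta/|A\theta|$, and put
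\[
P_\zeta r(\theta)=\EE\big[|A\theta|^{\zeta-1}r(A\cdot\theta)\big],\qquad (r,r')=\int_\Sc r(J\theta)r'(\theta)\,\d\theta .
\]
With $\theta=Y/|Y|$, we have $P(|Y|^{\zeta-1}r)=|Y|^{\zeta-1}P_\zeta r$. The map $\theta\mapsto A\cdot\theta$ has Jacobian $|A\theta|^{-2}$. Hence $P_0$ is an average of unitary operators, and
\begin{equation}\label{circ}
\|P_\zeta\|\le\EE\|A\|^{|\Re\zeta|},\qquad (r,P_\zeta r')=(P_{-\zeta}r,r').
\end{equation}
For nonnegative $r,r'$, the second identity holds for all real $\zeta$. When $K=1$, the operator $P_0$ is the Kunz--Souillard operator \cite{ks} in angular coordinates.

\begin{lemma}\label{kernel}
\begin{itemize}
\item[(i)] The densities $\rho_v$ and $\rho_\xi$ are at most $C/(1+y^2)$. Moreover, $\EE\|A\|^s<\infty$ for $s<1$, and $\EE|AY|^{-2}\le C|Y|^{-2}$.
\item[(ii)] For $|\Re\zeta|\le1$, the operator $P_\zeta^2$ has a kernel $q_\zeta$ with $|q_\zeta|\le C$. For real $s$ and $t\ne0$, we have $|q_{s+it}|<q_s$ wherever $q_s>0$. Also $\|P_{it}^2\|\to0$ as $|t|\to\infty$.
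\item[(iii)] We have $\PP(|v|<2)>0$. There is $n_0\ge2$ such that $P_s^{n_0}r\ge c\int r\,\d\theta$ for all $r\ge0$ and $s\in[-1,1]$. Finally, $\rho_\xi>0$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The reciprocal of a variable with bounded density has density at most $C/y^2$. A sum of $k$ independent variables with densities at most $C/y^2$ has density at most $k^3C/y^2$, because one summand must have modulus at least $|y|/k$. Now $\rho_v$ and $\rho_\xi$ are bounded by $\|\rho\|_\infty$, and $m$ has the law of $1/\xi$. This proves the density bounds and the moment bound. The last bound follows from $|AY|^2=y_1^2(1+(v-y_2/y_1)^2)$ by convolving two Cauchy densities.

(ii) If $\theta_1\ne0$, then $M_2\theta$ has a density in $\RR^2$. Let $q(\theta,\theta',x)$ be the density of $(\pm M_2\cdot\theta,\log|M_2\theta|)$, with an independent fair sign. Then
\[
q_\zeta(\theta,\theta')=\int_\RR\e^{(\zeta-1)x}q(\theta,\theta',x)\,\d x .
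\]
In the coordinate $y=\theta_1/\theta_2$, the matrix $A$ acts by $y\mapsto v-1/y$, and $\d\theta=\d y/(1+y^2)$. After one step the density of $y$ is at most $\|\rho\|_\infty$. After two steps it is at most $C/(1+y^2)$, by the argument in (i). Thus $q_1\le C$. By \eqref{circ}, $q_{-1}(\theta,\theta')=q_1(J\theta',J\theta)\le C$, and H\"older's inequality gives $|q_\zeta|\le C$ in between.

The strict inequality is a general property of Fourier transforms of densities. The Riemann--Lebesgue lemma and dominated convergence show that the Hilbert--Schmidt norm of $P_{it}^2$ tends to zero.

(iii) Suppose that $|v|\ge2$ almost surely. Along the ray we have $u_{j+1}=v_ju_j-u_{j-1}$, so $|u_1|\ge|u_0|$ would make $|u_j|$ nondecreasing. Hence $|m|<1$ almost surely. Then $\EE\rho(E+\Sigma)=\EE\rho_v(m_1+m_2)=0$, because $m_1+m_2$ has a density carried by $(-2,2)$. This contradicts $E\in\cE$.

Put $\bar\rho=\rho_v\one_{(-2,2)}$ and $\bar Pr(\theta)=\EE[r(A\cdot\theta);|v|<2]$. Then $P_sr\ge c\bar Pr$ for $r\ge0$. In the coordinate $y$, the kernel of $\bar P^2$ is
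\[
\int\bar\rho(y'+1/y)\,\bar\rho(y''+1/y')\,\d y'.
\]
It is continuous in $(y,y'')$ for $y\ne0$, since $\bar\rho$ is bounded and translations are continuous in $L^1$. It is not identically zero. So there are open arcs $O,O'$ such that $\bar P^2r\ge c\one_O\int_{O'}r\,\d\theta$ for $r\ge0$.

Fix $v_0\in\supp\rho_v\cap(-2,2)$. For $v=2\cos\vartheta$ near $v_0$, the matrix $A=A(v)$ is conjugate to the rotation by $\vartheta$, through a matrix depending continuously on $v$. Let $\mathcal K$ be the conjugate of the rotation group that corresponds to $v_0$. It is compact and acts transitively on $\Sc$. Conditioned on $v$ lying in a small neighborhood of $v_0$, the angle $k\vartheta$ becomes uniform modulo $2\pi$ as $k\to\infty$, by the Riemann--Lebesgue lemma. So, given $\varepsilon>0$, there is $k$ such that each element of $\mathcal K$ is within $\varepsilon$ of some $A(v)^k$ with $v\in\supp\rho_v\cap(-2,2)$.

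For small $\varepsilon$ it follows that, for every $\theta$, each of the events $\{M_k\cdot\theta\in O\}$ and $\{M_k^{-1}\cdot\theta\in O'\}$ occurs with positive probability jointly with $|v_1|,\dots,|v_k|<2$. These probabilities are lower semicontinuous in $\theta$, hence bounded below. Therefore $\bar P^k\one_O\ge c$ and $\int_{O'}\bar P^kr\,\d\theta\ge c\int r\,\d\theta$. We may take $n_0=2k+2$.

By \eqref{rec}, the law of the direction of $(\xi,1)$ is invariant under the Markov operator $P_1$. It therefore dominates $c\,\d\theta$, and $\rho_\xi>0$.
\end{proof}

The argument for $\rho_\xi>0$ used only $\PP(N<\infty)=1$ and $\PP(|v|<2)>0$. In turn, $\rho_\xi>0$ implies $\EE\rho(E+\Sigma)=\EE\rho_\xi(m)>0$. This proves that $\cE=\supp\rho+(-2,2)$ when $K=1$.

By \eqref{circ} and Lemma \ref{kernel}(i), $P_\zeta$ is analytic for $|\Re\zeta|<1$. By Cauchy's estimates, it is Lipschitz in operator norm on $|\Re\zeta|\le1/2$.

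\begin{proposition}\label{pf}
Let $-1<s<1$. The spectral radius $\kappa(s)$ of $P_s$ is an algebraically simple eigenvalue, and the rest of the spectrum lies in a smaller disc. Its eigenfunction $r_s$ satisfies $c\le r_s\le C$, and
\begin{equation}\label{pfconv}
\kappa(s)^{-n}P_s^nr\longrightarrow\frac{(r_{-s},r)}{(r_{-s},r_s)}\,r_s\quad\text{in }L^\infty,\qquad r\in L^2(\Sc).
\end{equation}
Both $\kappa$ and $r_s\in L^\infty$ extend analytically near $s$. For $t\ne0$, the spectral radius of $P_{s+it}$ is less than $\kappa(s)$. Finally,
\[
\kappa(-s)=\kappa(s)<1,\qquad(\log\kappa)''(s)>0,\qquad \kappa(1-b)=\e^{-\alpha_b}\quad(0<b\le1).
\]
\end{proposition}

\begin{proof}
Jentzsch's theorem \cite[Theorem V.6.6]{schaefer} states that a compact integral operator with a strictly positive kernel has a simple, strictly dominant positive eigenvalue, with a positive eigenfunction. It applies to $P_s^{n_0}$, and its conclusion passes to $P_s$. The bounds on $r_s$ follow from Lemma \ref{kernel}(ii) and (iii). Evenness of $\kappa$ and the form of the limit in \eqref{pfconv} follow from \eqref{circ}. Analyticity is standard perturbation theory. Convergence and analyticity pass from $L^2$ to $L^\infty$ because $q_\zeta$ is bounded.

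As $P_{s+it}^2$ is compact, the nonzero spectrum of $P_{s+it}$ consists of eigenvalues. If $P_{s+it}r=\lambda r$ with $r\neq0$ and $t\ne0$, then
\[
|\lambda|^2(r_{-s},|r|)\le\iint r_{-s}(J\theta)\,|q_{s+it}(\theta,\theta')|\,|r(\theta')|\,\d\theta\,\d\theta'<\kappa(s)^2(r_{-s},|r|).
\]
This proves the claim about $P_{s+it}$.

For strict convexity we use the classical ridge argument for characteristic functions. Near $s$ we have $|\kappa(\zeta)|\le\kappa(\Re\zeta)$, with strict inequality off the real axis. So $\log\kappa$ is not affine. Let $\beta(\zeta-s)^k$ be its first nonzero Taylor term with $k\ge2$. Then $\beta\cos k\vartheta\le\beta\cos^k\vartheta$ for all $\vartheta$. The choice $\vartheta=\pi/k$ excludes $\beta<0$, and $\vartheta=2\pi/k$ then excludes $k\ge3$.

Next, $\kappa(s)^n$ is comparable to $\int P_s^n1\,\d\theta=\EE\int|M_n\theta|^{s-1}\d\theta$. This is at most $2\pi$, because $\int|M_n\theta|^{-2}\d\theta=2\pi$. Hence $\kappa\le1$, and strict convexity gives $\kappa<1$. For $0<b<1$, the integral $\int|M_n\theta|^{-b}\d\theta$ is comparable to $\|M_n\|^{-b}$, so $\kappa(1-b)=\e^{-\alpha_b}$. For $b=1$, use
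\[
\big(\EE\|M_n\|^{-b'}\big)^{1/b'}\le\EE\|M_n\|^{-1}\le\frac1{2\pi}\int P_0^n1\,\d\theta
\]
and let $b'\uparrow1$ after taking exponential rates.
\end{proof}

From now on we normalize $(r_0,r_0)=1$ and write
\[
\kappa=\kappa(0)=\e^{-\alpha},\qquad \sigma^2=\kappa''(0)/\kappa,\qquad \varphi_\zeta(Y)=|Y|^{\zeta-1}r_\zeta(Y/|Y|).
\]
Thus $P\varphi_\zeta=\kappa(\zeta)\varphi_\zeta$. To compare $T$ with $P$ we need a small moment of $N$, which turns out to be automatic.

\begin{lemma}\label{moment}
There is $\varepsilon_0\in(0,1/4]$ such that $\EE N^{\varepsilon_0}$, $\EE w^{\varepsilon_0}$ and $\EE\eta^{\varepsilon_0}$ are finite.
\end{lemma}

\begin{proof}
Since $\EE|m|^{1/2}<\infty$, it suffices to find a finite positive moment of $\hat N=N/(1+m^2)$. Consider the branch rooted at $x_1$, for which $1+m^2=u_0^2+u_1^2$.

Let $K=1$. The direction $\theta_k$ of $(u_k,u_{k+1})$ has a density and is independent of $A_1,\dots,A_k$. By \eqref{path}, $\hat N\le\sum_{k\ge0}|A_1\cdots A_k\theta_k|^{-2}$. Hence $\EE\hat N^{1/4}\le C\sum_k\kappa(1/2)^k<\infty$.

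Let $K\ge2$. The sum of $u^2$ over the branch rooted at $x_4$ is $(u_3^2+u_4^2)\hat N'$, where $\hat N'$ is a copy of $\hat N$ independent of $A_1A_2A_3$. By \eqref{path},
\[
\hat N\ge\hat N'\,\|A_1A_2A_3\|^{-2}.
\]
The same inequality holds for each of the $K^3\ge8$ vertices in the generation of $x_4$, and the corresponding copies of $\hat N$ are independent. Choose $R>1$ with $\PP(\|M_3\|^2\le R)\ge1/2$, and put $F(t)=\PP(\hat N>t)$. Bonferroni's inequality and $F(t)\to0$ give
\[
F(t)\ge4F(Rt)-K^6F(Rt)^2\ge2F(Rt)
\]
for all large $t$. So $F$ decays at least like a negative power.
\end{proof}

Put $B=P-T$, $\omega(Y)=\min(1,|Y|)$ and $\chi=\one_{\{|Y|\le1\}}$. For $0<\varepsilon\le2$ we have
\begin{equation}\label{kill}
0\le1-\e^{-wy_1^2}\le w^{\varepsilon/2}\omega(Y)^\varepsilon .
\end{equation}
H\"older's inequality and the bound on $\EE|AY|^{-2}$ now give
\begin{equation}\label{Bphi}
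B\varphi_s\le C\omega^\varepsilon\varphi_s,\qquad -1<s<1,\quad0<\varepsilon\le(1+s)\varepsilon_0 .
\end{equation}
Lemma \ref{kernel} also shows that
\begin{equation}\label{gbound}
0<g_a(Y)\le C|y_1|^a\e^{-y_1^2}|Y|^{-2}\le C\omega^a|Y|^{-2},\qquad a>0.
\end{equation}

\subsection{The regime $b>1$}

Let $\cH_\delta$ be the space of even functions on $\RR^2$ with finite norm $\|f\|_\delta=\|\omega^{-\delta}f\|_{L^2}$. Define $\dot\cH_\delta$ in the same way with $|Y|$ in place of $\omega$. The form $[\cdot,\cdot]$ is continuous on $\cH_{-\delta}\times\cH_\delta$. We always take $0<\delta\le\varepsilon_0/2$. Then
\begin{equation}\label{norms}
\|f\|_{\dot\cH_\delta}\le\|f\|_\delta\le\|f\|_{\dot\cH_\delta}+\|f\|_{-\delta}.
\end{equation}
By \eqref{gbound}, $g_a\in\cH_\delta$ whenever $\delta<a-1$.

\begin{lemma}\label{green}
The operators $P$ and $T$ are bounded on $\cH_{\pm\delta}$ and on $\dot\cH_\delta$, and $B$ is bounded from $\cH_{-\delta}$ to $\cH_\delta$. On $\cH_0$ we have $\|T^n\|\le\|P^n\|\le C\kappa^n$. For $|\lambda|>\kappa$, the resolvent $R(\lambda)=(\lambda-T)^{-1}$ satisfies
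\begin{equation}\label{apriori}
\|R(\lambda)g\|_{-\delta}+\|(\lambda-P)R(\lambda)g\|_\delta\le C\|g\|_\delta,
\end{equation}
with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
The ratios $|AY|/|Y|$ and $\omega(AY)/\omega(Y)$ lie between $\|A\|^{-1}$ and $\|A\|$, and $A$ preserves Lebesgue measure. This proves the boundedness of $P$ and $T$. Together with \eqref{kill}, it gives $\|Bf\|_\delta\le\EE[w^\delta\|A\|^\delta]\,\|f\|_{-\delta}$, and the expectation is finite by the Cauchy--Schwarz inequality.

By \eqref{sym}, the $L^2$ adjoints of $P$ and $T$ are their conjugates by $J$. So in Schur's test with a radial test function only one inequality has to be checked. The test function $|Y|^{-1}$ is comparable to $\varphi_0$ and gives $\|P^n\|\le C\kappa^n$.

Put $\bar T=T/\kappa$ and $G=\sum_{n\ge0}\bar T^n$. We bound $G$ by constructing a supersolution. Since $w\ge1$, we have $T^2\varphi_0(Y)\le\kappa\,\EE[\e^{-|AY|^2}\varphi_0(AY)]$. Restricting to the event $|v|<2$, we get
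\begin{equation}\label{lyap1}
\varphi_0-\bar T^2\varphi_0\ge\kappa^{-1}\EE\big[(1-\e^{-|AY|^2})\varphi_0(AY)\big]\ge c\,\omega^2\varphi_0 .
\end{equation}
Let $\varepsilon=2\delta$ and $f=\min(\varphi_0,\varphi_\varepsilon)$. Then $f\ge\varphi_\varepsilon-\varphi_\varepsilon^2/\varphi_0\ge\varphi_\varepsilon-C\varphi_{2\varepsilon}$. By \eqref{Bphi},
\begin{equation}\label{lyap2}
\bar Tf-f\ge\big(\kappa(\varepsilon)/\kappa-1-C|Y|^\varepsilon\big)\varphi_\varepsilon .
\end{equation}
As $\kappa(\varepsilon)>\kappa$, the right side is at least $c\varphi_\varepsilon$ in a small disc about the origin. Outside this disc, $\bar Tf-f\ge-\varphi_0$. Put $\Phi=C_1(\varphi_0+\bar T\varphi_0)-f$ with $C_1$ large. By \eqref{lyap1} and \eqref{lyap2},
\[
0\le\Phi\le2C_1\varphi_0,\qquad\Phi-\bar T\Phi\ge c\,\omega^{2\delta}\varphi_0 .
\]
Applying $\bar T^n$ and summing gives $G(\omega^{2\delta}|Y|^{-1})\le C|Y|^{-1}$. Schur's test with the function $\omega^\delta|Y|^{-1}$ shows that $\omega^\delta G\omega^\delta$ is bounded on $L^2$.

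Finally, $|R(\lambda)g|\le\kappa^{-1}G|g|$ and $(\lambda-P)R(\lambda)g=g-BR(\lambda)g$. This proves \eqref{apriori}.
\end{proof}

The next lemma continues the resolvent across the circle $|\lambda|=\kappa$. Near $\lambda=\kappa$ the natural variable is $\zeta$, where $\lambda=\kappa(\zeta)$.

\begin{lemma}\label{cont}
The following hold for every sufficiently small $\delta>0$.
\begin{itemize}
\item[(i)] Each $\lambda_0\ne\kappa$ with $|\lambda_0|=\kappa$ belongs to the resolvent set of $T$ on $\cH_{\delta'}$ for some $\delta'\in(0,\delta]$.
\item[(ii)] For $\zeta$ in a disc about $0$, the operator
\[
L(\zeta):\CC\oplus\cH_\delta\to\cH_\delta,\qquad L(\zeta)(\beta,f)=(\kappa(\zeta)-T)(\beta\chi\varphi_\zeta+f),
\]
is bounded, invertible and analytic in $\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
The Mellin transform $\hat F(s)(\theta)=\int_0^\infty t^{-s}F(t\theta)\,\d t$ satisfies $\widehat{PF}(s)=P_s\hat F(s)$. Up to a constant, it maps $\cH_0$ and $\dot\cH_\delta$ isometrically onto the square-integrable $L^2(\Sc)$-valued functions on the lines $\Re s=0$ and $\Re s=\delta$, respectively. For $F\in\cH_\delta$ and $|\lambda|>\kappa$,
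\[
(\lambda-P)^{-1}F=\frac1{2\pi i}\int_{\Re s=0}|Y|^{s-1}(\lambda-P_s)^{-1}\hat F(s)\,\d s .
\]
Suppose that $(\lambda-P_s)^{-1}$ is analytic on the strip $0\le\Re s\le\delta$, apart from at most one simple interior pole, and is bounded away from that pole. Then we may move the contour to $\Re s=\delta$. For $F\in C_c^\infty(\RR^2\setminus\{0\})$ this is Cauchy's theorem. It extends by density, since $F\mapsto\hat F(s)$ is continuous on $\cH_\delta$ for $0<\Re s<\delta$. Taking $F=(\lambda-P)R(\lambda)g$ and using \eqref{apriori}, we obtain
\begin{equation}\label{shift}
R(\lambda)g=(\text{residue term})+\tilde f,\qquad\|\tilde f\|_{\dot\cH_\delta}\le C\|g\|_\delta\sup_{\Re s=\delta}\|(\lambda-P_s)^{-1}\| .
\end{equation}

(i) By Proposition \ref{pf}, $\lambda_0-P_{it}$ is invertible for all real $t$. The inverse is uniformly bounded, since $\|P_{it}\|\le1$ and $\|P_{it}^2\|\to0$. By Lipschitz continuity, $(\lambda-P_s)^{-1}$ is uniformly bounded for $\lambda$ near $\lambda_0$ and $0\le\Re s\le\delta'$, if $\delta'$ is small. Apply \eqref{shift} with $\delta'$ in place of $\delta$. There is no residue, so \eqref{norms} and \eqref{apriori} give $\|R(\lambda)g\|_{\delta'}\le C\|g\|_{\delta'}$ for such $\lambda$ with $|\lambda|>\kappa$. A resolvent cannot stay bounded as its argument approaches the spectrum. This proves (i).

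(ii) For small $\zeta$, the function $\chi\varphi_\zeta$ is analytic with values in $\cH_{-\delta}$, and $(1-\chi)\varphi_\zeta$ is analytic with values in $\dot\cH_\delta$. We have
\[
(\kappa(\zeta)-P)\chi\varphi_\zeta=-(\kappa(\zeta)-P)(1-\chi)\varphi_\zeta .
\]
By \eqref{norms}, this function is analytic with values in $\cH_\delta$. So is $B\chi\varphi_\zeta$. Hence $L(\zeta)$ is bounded and analytic.

Choose $\varepsilon_1>0$ so small that, for $|s|\le\varepsilon_1$, the only spectrum of $P_s$ in a fixed neighborhood of $\kappa$ is $\kappa(s)$, and $\kappa(s)$ is an injective function of $s^2$. This is possible because $\kappa$ is even and $\kappa''(0)>0$. As in (i), if $\delta<\varepsilon_1/2$ is small enough, then $(\lambda-P_s)^{-1}$ is uniformly bounded for $\lambda$ near $\kappa$, $0\le\Re s\le\delta$ and $|\Im s|\ge\varepsilon_1/2$.

Fix such a $\delta$, and let $\lambda=\kappa(\zeta)>\kappa$ with $\zeta>0$ small. The only singularity of $(\lambda-P_s)^{-1}$ in the strip is a simple pole at $s=\zeta$, and the range of its residue is $\CC r_\zeta$. The supremum in \eqref{shift} stays bounded as $\zeta\downarrow0$. Thus
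\[
R(\kappa(\zeta))g=\beta\varphi_\zeta+\tilde f,\qquad\|\tilde f\|_{\dot\cH_\delta}\le C\|g\|_\delta,
\]
for some $\beta\in\CC$. Restricting this identity to $1\le|Y|\le2$ and using \eqref{apriori} gives $|\beta|\le C\|g\|_\delta$. The function $f=R(\kappa(\zeta))g-\beta\chi\varphi_\zeta$ equals $\tilde f$ inside the unit disc and $R(\kappa(\zeta))g$ outside it. So $\|f\|_\delta\le C\|g\|_\delta$, and $L(\zeta)(\beta,f)=g$.

For these $\zeta$, the operator $L(\zeta)$ is also injective, because $\kappa(\zeta)-T$ is injective on $\cH_0$ and $\chi\varphi_\zeta\in\cH_0\setminus\cH_\delta$. Hence $\|L(\zeta)^{-1}\|\le C$ uniformly as $\zeta\downarrow0$. A Neumann series now shows that $L(\zeta)$ is invertible in a full neighborhood of $0$.
\end{proof}

For $g\in\cH_\delta$, write
\[
(\beta_g(\zeta),f_g(\zeta))=L(\zeta)^{-1}g,\qquad U_g(\zeta)=\beta_g(\zeta)\chi\varphi_\zeta+f_g(\zeta).
\]
Then $U_g$ is analytic near $0$ with values in $\cH_{-\delta}$. It satisfies $(\kappa(\zeta)-T)U_g(\zeta)=g$, and it equals $R(\kappa(\zeta))g$ for small $\zeta>0$.

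We use the following case of the transfer theorem of Flajolet and Odlyzko \cite{fo}. Let $F(x)=\sum c_nx^n$ be analytic in the unit disc and continue analytically across each boundary point other than $1$. Suppose that near $1$ it is a convergent series $\sum_{k\ge-1}F_k(1-x)^{k/2}$. Then
\begin{equation}\label{darboux}
c_n=\frac{F_{-1}}{\sqrt{\pi n}}+O(n^{-3/2}),\qquad\text{and}\qquad c_n=-\frac{F_1}{2\sqrt\pi}\,n^{-3/2}+O(n^{-5/2})\ \text{ if }F_{-1}=0 .
\end{equation}
We also need the dilations $D_tf(Y)=tf(tY)$ for $t>0$. They preserve $[\cdot,\cdot]$ and are bounded on $\cH_{\pm\delta}$.

\begin{proposition}\label{rankone}
There is a nonzero function $h\ge0$ with $Th=\kappa h$ that has the following properties for all small $\delta$. It belongs to $\cH_{-\delta}$. For $f,g\in\cH_\delta$ and $t>0$,
\begin{gather}
[f,T^ng]=\sqrt{\frac2\pi}\,\frac{\kappa^n}{\sigma^3n^{3/2}}\Big([h,f]\,[h,g]+O(n^{-1})\Big),\label{llt}\\
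\lim_{x\uparrow1}\,(1-x)\sum_{k\ge0}x^k\kappa^{-k}[D_th,T^kg]=[h,g]=\tfrac12\kappa\sigma^2\beta_g(0).\label{abel}
\end{gather}
\end{proposition}

\begin{proof}
Let $\dot\varphi=\partial_\zeta\varphi_\zeta|_{\zeta=0}$. Since $\kappa'(0)=0$, differentiating $L(\zeta)(1,0)$ shows that $g_*=(\kappa-T)\chi\dot\varphi$ belongs to $\cH_\delta$. Put
\[
h=-\chi\dot\varphi+U_{g_*}(0).
\]
Then $h\in\cH_{-\delta}$ and $Th=\kappa h$. Differentiating $(\kappa(\zeta)-T)U_g(\zeta)=g$ gives $(\kappa-T)U_g'(0)=0$. So $U_g'(0)+\beta_g(0)h$ is annihilated by $\kappa-T$. It also lies in $\CC\chi\varphi_0+\cH_\delta$. As $L(0)$ is injective,
\begin{equation}\label{deriv}
U_g'(0)=-\beta_g(0)\,h .
\end{equation}

By the definition of $h$, for every $t>0$ we can write
\[
D_th=\chi\varphi_0\log(1/|Y|)+\chi|Y|^{-1}r(Y/|Y|)+\tilde f,
\]
with $r$ bounded and $\tilde f\in\cH_\delta$. Only $r$ and $\tilde f$ depend on $t$. In polar coordinates, $\int_0^1y^{\zeta-1}\log(1/y)\,\d y=\zeta^{-2}$ and $(r_0,r_0)=1$ give
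\begin{equation}\label{double}
[D_th,\chi\varphi_\zeta]=\zeta^{-2}+O(\zeta^{-1}),\qquad\zeta\downarrow0 .
\end{equation}
Since $\kappa(\zeta)-\kappa\sim\frac12\kappa\sigma^2\zeta^2$, it follows that
\[
(\kappa(\zeta)-\kappa)\,[D_th,R(\kappa(\zeta))g]\longrightarrow\tfrac12\kappa\sigma^2\beta_g(0).
\]
We may expand $R$ in its series here, because $[\,|D_th|,U_{|g|}(\zeta)]<\infty$. With $x=\kappa/\kappa(\zeta)$, the left side becomes the Abel mean in \eqref{abel}. For $t=1$, every term $\kappa^{-k}[h,T^kg]$ equals $[h,g]$ by \eqref{sym}. This proves \eqref{abel}.

Now let
\[
F(x)=\sum_{n\ge0}\kappa^{-n}[f,T^ng]\,x^n=\lambda\,[f,R(\lambda)g],\qquad\lambda=\kappa/x .
\]
By Lemma \ref{cont}(i), $F$ continues across each point of the unit circle other than $1$. The equation $x=\kappa/\kappa(\zeta)$ defines $\zeta$ as an odd analytic function of $\sqrt{1-x}$, with $\zeta\sim\sqrt2\,\sigma^{-1}\sqrt{1-x}$. Near $x=1$ we have $F(x)=\kappa(\zeta)[f,U_g(\zeta)]$. Hence $F_{-1}=0$, and by \eqref{deriv} and \eqref{abel},
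\[
F_1=-\frac{\sqrt2\,\kappa}{\sigma}\beta_g(0)[h,f]=-\frac{2\sqrt2}{\sigma^3}[h,f][h,g].
\]
Now \eqref{darboux} gives \eqref{llt}.

By \eqref{llt}, $[h,f][h,g]\ge0$ for all nonnegative $f,g\in\cH_\delta$. So $h$ is real and has constant sign. By \eqref{double}, it is nonzero and the sign is positive. Finally, \eqref{llt} determines such a function uniquely, so $h$ does not depend on $\delta$.
\end{proof}

The limit in \eqref{abel} does not depend on $t$. This is the form that independence of the initial state takes in our setting. As in \cite{lzz}, we convert it into a statement about distributions by means of moment generating functions.

\begin{proposition}\label{mgf}
Let $a,b>1$ and $p=\frac{a+b}2-1$. Under $\QQ_n$, let $\tau$ be a Gamma variable with shape $p$ and scale $1$, independent of $\psi$. Put $X_k=\tau\sum_{j\le k}\mu_j$ and $X_k'=\tau\sum_{j\ge n-k}\mu_j$. For $z,z'\ge1$,
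\[
\lim_{k\to\infty}\lim_{n\to\infty}\QQ_n\big[\e^{-(z-1)X_k-(z'-1)X'_k}\big]=z^{-(a-1)/2}(z')^{-(b-1)/2}.
\]
\end{proposition}

\begin{proof}
For $n>2k$, take $z_j=z$ for $j\le k$, $z_j=z'$ for $j\ge n-k$, and $z_j=1$ otherwise. Since $\sum_j\mu_j=1$, integrating out $\tau$ shows that the expectation equals $\QQ_n[(\sum_jz_j\mu_j)^{-p}]$. By Theorem \ref{dual} and \eqref{sym}, this is
\[
\frac{[T_{z'}^kg_{b,z'},\,T^{n-1-2k}\,T_z^kg_{a,z}]}{[g_b,T^{n-1}g_a]} .
\]
The definitions give $T_zD_{\sqrt z}=D_{\sqrt z}T$ and $g_{a,z}=z^{-(a-1)/2}D_{\sqrt z}\,g_a$. Also $[h,g_a]>0$, because $g_a>0$. By \eqref{llt}, the ratio tends to $\Phi_{a,k}(z)\Phi_{b,k}(z')$ as $n\to\infty$, where
\[
\Phi_{a,k}(z)=z^{-(a-1)/2}\,\frac{\kappa^{-k}[D_{1/\sqrt z}\,h,T^kg_a]}{[h,g_a]} .
\]
Since $\Phi_{b,k}(1)=1$, we have $\Phi_{a,k}(z)=\lim_n\QQ_n[\e^{-(z-1)X_k}]$, which is nonincreasing in $k$. Its limit is therefore its Abel limit, and this is $z^{-(a-1)/2}$ by \eqref{abel}. The same applies to $\Phi_{b,k}$.
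\end{proof}

\subsection{The regimes $b=1$ and $b<1$}

For $0<b\le1$ we separate the leading part of $g_b$ at the origin. Put
\[
g_b^0(Y)=|y_1|^{b-2}\rho_\xi(y_2/y_1)=|Y|^{b-2}\ell_b(Y/|Y|).
\]
By Lemma \ref{kernel}, $0<\ell_b\le C$. For $0<\varepsilon\le b\varepsilon_0$, H\"older's inequality and Lemma \ref{moment} give
\[
\EE[\rho(E+S+y)\,\eta^{\varepsilon/2}]\le C\rho_\xi(y)^{1-b/2}\le C(1+y^2)^{b/2-1}.
\]
Since $1-\e^{-\eta y_1^2}\le\eta^{\varepsilon/2}|Y|^\varepsilon$, it follows that
\begin{equation}\label{gdiff}
0\le g_b^0-g_b\le C|Y|^{b-2+\varepsilon}.
\end{equation}

\begin{proposition}\label{inter}
For $a>1$,
\[
\lim_{n\to\infty}\sqrt n\,\kappa^{-n}[g_1,T^ng_a]=\sqrt{\frac2\pi}\,\frac{(\ell_1,r_0)\,[h,g_a]}{\sigma}>0 .
\]
\end{proposition}

\begin{proof}
By \eqref{gbound} and \eqref{gdiff}, $g_1-\chi g_1^0\in\cH_\delta$ for small $\delta$. Write $g=g_a$. For small $\zeta>0$,
\[
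[g_1,U_g(\zeta)]=\frac{\beta_g(\zeta)\,(\ell_1,r_\zeta)}{\zeta}+(\text{a function analytic at }0).
\]
By Tonelli's theorem, $F(x)=\sum_n\kappa^{-n}[g_1,T^ng]x^n$ equals $\kappa(\zeta)[g_1,U_g(\zeta)]$ at $x=\kappa/\kappa(\zeta)$. So $F$ converges in the unit disc, where it equals $\lambda[g_1,R(\lambda)g]$ with $\lambda=\kappa/x$. Since $g_1\in\cH_{-\delta'}$ for every $\delta'>0$, Lemma \ref{cont}(i) continues $F$ across the unit circle away from $1$. Now \eqref{darboux} applies with $F_{-1}=\kappa\sigma\beta_g(0)(\ell_1,r_0)/\sqrt2$, and \eqref{abel} gives the stated constant.
\end{proof}

\begin{proposition}\label{strong}
If $0<b<1$ and $a+b>2$, then $\kappa(1-b)^{-n}[g_b,T^ng_a]$ has a limit in $(0,\infty)$.
\end{proposition}

\begin{proof}
Put $s=b-1<0$, and choose $0<\varepsilon\le\min(b\varepsilon_0,|s|)$. Then $\kappa(s+\varepsilon)<\kappa(s)=\kappa(1-b)$. By \eqref{gdiff} and \eqref{Bphi},
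\begin{equation}\label{summ}
T^j(g_b^0-g_b)+T^jB\varphi_s\le C\kappa(s+\varepsilon)^j\varphi_{s+\varepsilon},\qquad j\ge0 .
\end{equation}
By \eqref{pfconv}, $\kappa(s)^{-n}P^ng_b^0/\varphi_s$ converges uniformly to a constant $c_1>0$. Insert this and \eqref{summ} into
\[
T^ng_b^0=P^ng_b^0-\sum_{j=0}^{n-1}T^jBP^{n-1-j}g_b^0 .
\]
Dominated convergence gives
\[
\kappa(s)^{-n}T^ng_b\longrightarrow h_b:=c_1\Big(\varphi_s-\sum_{j\ge0}\kappa(s)^{-j-1}T^jB\varphi_s\Big).
\]
The limit is nonnegative. By \eqref{summ}, it is at least $c_1(1-C|Y|^\varepsilon)\varphi_s$, so it is positive near the origin.

The sequence on the left is bounded by $C\varphi_s$. Also $[g_a,\varphi_s]<\infty$, by \eqref{gbound} and $a+b>2$. Hence $\kappa(s)^{-n}[T^ng_b,g_a]\to[h_b,g_a]\in(0,\infty)$, and \eqref{sym} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequalities $0<\alpha_b<\alpha$ follow from Proposition \ref{pf}. Part (i) follows from \eqref{dual1} and \eqref{llt}, with
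\begin{equation}\label{defM}
\cM(a)=(2/\pi)^{1/4}(\kappa\sigma^3)^{-1/2}\,[h,g_a].
\end{equation}
Parts (ii) and (iii) follow from \eqref{dual1} and Propositions \ref{inter} and \ref{strong}.

For $a=b=1$ the normalization of $u$ cancels, as in \cite{ks}. By \eqref{path},
\begin{equation}\label{ksformula}
\cC_{1,1}(n,E)=\EE\Big[\rho\Big(E+S_0+\frac{u_1}{u_0}\Big)\Big|\frac{u_n}{u_0}\Big|\Big]=\int_\RR\rho_\xi(y)\,(P^{n-1}g_1^0)(y,1)\,\d y=\tfrac12(\ell_1,P_0^{n-1}\ell_1).
\end{equation}
The last step is the substitution $y=\theta_1/\theta_2$. By \eqref{pfconv}, $\kappa^{-n}\cC_{1,1}(n,E)\to(\ell_1,r_0)^2/(2\kappa)$, which proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{yaglom}]
(i) Let $\Phi$ be a bounded Borel function of $(u_j/u_0)_{1\le j\le k}$. Insert it in the proof of Theorem \ref{dual}, with all $z_j=1$, and average first over the pieces containing $x_0,\dots,x_k$. This gives
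\[
\QQ_n[\Phi]=\frac{[g_b,T^{n-1-k}g^\Phi]}{[g_b,T^{n-1}g_a]},
\]
where $g^\Phi$ depends on neither $b$ nor $n$, and $|g^\Phi|\le\|\Phi\|_\infty T^kg_a\in\cH_\delta$. By \eqref{llt}, $\QQ_n[\Phi]\to\kappa^{-k}[h,g^\Phi]/[h,g_a]$. The limit is free of $b$. It defines a measure by monotone convergence, and its total mass is $1$ because $Th=\kappa h$.

(ii) Use Proposition \ref{mgf} and a diagonal argument over rational $z,z'$. We obtain $k_n\to\infty$ with $k_n<\min(j_n,n-j_n)$ such that $(X,X')=(X_{k_n},X'_{k_n})$ converges in law to a pair of independent Gamma variables with shapes $\frac{a-1}2$ and $\frac{b-1}2$. These shapes add up to $p$, so $\QQ_n[\e^{-X-X'}-\e^{-\tau}]\to0$. Since $X+X'\le\tau$, it follows that $\tau-X-X'\to0$ in probability. Now
\[
X/\tau\le\mu_0+\dots+\mu_{j_n}\le1-X'/\tau .
\]
Both bounds differ from $X/(X+X')$ by a quantity that tends to $0$ in probability. The latter ratio converges to the stated Beta law.
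\end{proof}

\begin{proof}[Proof of Corollary \ref{line}]
(i) The operator $P_0$ is defined for every real $E$. It is an average of unitary operators against $\rho(\cdot+E)$, so it is a contraction and is norm continuous in $E$. Its square is compact, since Lemma \ref{kernel}(ii) uses only the density bound. Its spectral radius is therefore continuous in $E$. Let $\e^{-\alpha_*}$ be the maximum of this radius over $\mathcal S$. As $\cE$ is open and dense in $\mathcal S$, we have $\alpha_*=\inf_\cE\alpha$.

Fix $\varepsilon>0$. For each $E\in\mathcal S$, some power satisfies $\|P_0^k\|<\e^{-(\alpha_*-\varepsilon)k}$, and this persists near $E$. By compactness, $\|P_0^n\|\le C\e^{-(\alpha_*-\varepsilon)n}$ uniformly on $\mathcal S$. Also $\frac12\|\ell_1\|^2=\int\rho_\xi^2\le\|\rho\|_\infty$. Integrating \eqref{ksformula} gives, for $a\ge1$,
\[
\EE\sum_j|\psi_j(0)\psi_j(n)|^a\le\EE\sum_j|\psi_j(0)\psi_j(n)|\le C\e^{-(\alpha_*-\varepsilon)n}.
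\]
On the nonempty open set $\{E\in\cE:\alpha(E)<\alpha_*+\varepsilon\}$, Theorem \ref{main} gives $\e^{(\alpha_*+\varepsilon)n}\cC_{a,a}(n,E)\to\infty$. Fatou's lemma yields the matching lower bound.

Let $E$ minimize the continuous function $\gamma$ on $\mathcal S$. Since $E$ may be a spectral edge, we use Le Page's theorem \cite[Part A, Chapter V]{bl}, which applies to these transfer matrices at every energy. It states that for small $|t|$ and uniformly in $\theta$,
\[
\lim_{n\to\infty}\frac1n\log\EE|M_n\theta|^t=\gamma(E)t+\tfrac12\varsigma^2t^2+O(|t|^3),\qquad\varsigma^2>0 .
\]
For small $t>0$, Jensen's inequality gives $P_0^n1\ge(\EE|M_n\theta|^{-t})^{1/t}$. Hence the spectral radius of $P_0$ exceeds $\e^{-\gamma(E)}$, and $\alpha_*<\gamma(E)$.

(ii) We use the modified Pr\"ufer variables of \cite{pf}. Write $-E=2\cos k$ with $k\in(0,\pi)\setminus\{\pi/2\}$, and define $R=R(Y)>0$ and $\vartheta=\vartheta(Y)$ by $\e^{ik}y_1-y_2=R\,\e^{i\vartheta}$. With $\tilde V=V/\sin k$, a direct computation gives
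\[
\frac{R(AY)^2}{R(Y)^2}=1+\tilde V\sin2\vartheta+\tilde V^2\sin^2\vartheta,\qquad\vartheta(AY)=\vartheta+k+O(\lambda).
\]
Since $V$ is centered,
\[
\EE\frac{R(Y)}{R(AY)}=1+\frac{\lambda^2}{\sin^2k}\Big(-\frac1{16}+\frac14\cos2\vartheta-\frac3{16}\cos4\vartheta\Big)+O(\lambda^3).
\]
As $\e^{2ik}\ne1$ and $\e^{4ik}\ne1$, there is a real $\pi$-periodic trigonometric polynomial $\Theta$ with $\Theta(\vartheta)-\Theta(\vartheta+k)=\frac14\cos2\vartheta-\frac3{16}\cos4\vartheta$. For small $\lambda$, the function $f=R^{-1}(1+\lambda^2\Theta(\vartheta)/\sin^2k)$ is positive, even and homogeneous of degree $-1$. Uniformly in $Y$,
\[
Pf=\Big(1-\frac{\lambda^2}{16\sin^2k}+O(\lambda^3)\Big)f .
\]
Restrict this to $\Sc$ and pair it with $r_0>0$. We get $\kappa=1-\lambda^2/(16\sin^2k)+O(\lambda^3)$. Since $16\sin^2k=4(4-E^2)$, the claim follows.
\end{proof}

\end{document}
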